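\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\renewcommand\P{\mathbb P}
\renewcommand\O{\mathcal O}
\newcommand\cE{\mathcal E}
\newcommand\cP{\mathcal P}
\newcommand\cW{\mathcal W}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\NS{NS}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\sEnd{\mathcal{E}nd}
\DeclareMathOperator\sHom{\mathcal{H}om}
\DeclareMathOperator\Hilb{Hilb}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\mult{mult}
\DeclareMathOperator\tr{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
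\newtheorem{question}{Question}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The dimension of linear systems with a multiple point on abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the interpolation problem for one general point of arbitrary multiplicity, for every ample line bundle $L$ on every complex abelian surface. The dimension of the space of sections of $L$ vanishing to order $m$ at a general point is the integer nearest to half the volume of $L-(m+\frac12)E$ on the blow-up. Equivalently, the formula predicted for the plane by the Segre--Harbourne--Gimigliano--Hirschowitz conjecture holds here, with the negative curves arising from Pell's equation in place of $(-1)$-curves. The main step is a vanishing theorem that requires only half of the canonical class. It implies that if the Seshadri constant of $L$ is at least $m+\frac12$, then $L$ generates $(m-1)$-jets outside the finite set of its centers of symmetry.

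In Picard rank $1$ we obtain closed formulas, including one for the largest multiplicity of a curve in any complete linear system. We also answer a question of Honigs, McDonald and McDonald on the isolated fixed points of the inverse map on generalized Kummer varieties.
\end{abstract}

\maketitle

Several recent papers ask how singular a curve in an abelian surface can be. Knutsen and Lelli-Chiesa \cite{KLC} showed that a curve of geometric genus $2$ in a general polarized abelian surface has no point of multiplicity greater than $6$. Honigs, McDonald and McDonald \cite{HMM} compared eigenvalues of the inverse map $\iota$ to construct curves of higher genus with points of arbitrarily high multiplicity. Behind such results lies an interpolation problem: given an ample line bundle $L$ on an abelian surface $A$, a point $p$ and an integer $m$, compute $h^0(A,L\otimes I_p^m)$. The expected value is $\max\{0,\chi(L)-\binom{m+1}{2}\}$.

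For general points in the plane, the answer to the analogous problem is predicted by the Segre--Harbourne--Gimigliano--Hirschowitz (SHGH) conjecture (see \cite[\S1]{CM}): a $(-1)$-curve that meets a nonempty system in degree $-k-1<0$ adds $\binom{k+1}{2}$ to its dimension, and there are no other corrections. Nagata's conjecture, an asymptotic consequence, was recently proven \cite{Ope}, but the exact statement is open. De Volder and Laface \cite{DL} formulated a version for K3 surfaces. Zahariuc \cite{Zah} proved that any collection of general multiple points imposes the expected number of conditions on the \emph{primitive} linear system of a \emph{very general} K3 or abelian surface.

For other linear systems on abelian surfaces, the expected value can be wrong even for one point. The reason is the negative curves on the blow-up that Bauer and Szemberg constructed from Pell's equation \cite[Appendix]{Bau98}. These curves govern the Seshadri constant $\varepsilon(L)$, and they were determined by Bauer \cite{Bau99} in Picard rank $1$ and by Schmidt \cite{Sch} in general. This gives the asymptotic answer to the problem. Moreover, Kodaira vanishing gives the expected value when $m+1<\varepsilon(L)$; see \cite{Alv} for the resulting bounds on separation of jets, and \cite{Roj,Ito} for fractional twists of the ideal of a reduced point. These results leave open the multiplicities from $\varepsilon(L)-1$ up to the pseudoeffective threshold, which is the range where the most singular curves are found.

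In this paper, we determine the dimension at a general point for all $A$, $L$ and $m$. Let $\beta:Y\to A$ be the blow-up of a point, with exceptional curve $E$.

\begin{thm}\label{main}
Let $L$ be an ample line bundle on any complex abelian surface $A$, let $m\geq0$, and set $\delta=\beta^*L-(m+\frac12)E$. For general $p\in A$,
\[
h^0(A,L\otimes I_p^m)\ \text{ is the integer nearest to }\ \tfrac12\vol(\delta).
\]
Explicitly:
\begin{enumerate}[(a)]
\item If $\delta$ is not pseudoeffective, then $h^0(A,L\otimes I_p^m)=0$.
\item If $\delta$ is pseudoeffective, let $C_1,\ldots,C_s$ be the integral curves with $\delta\cdot C_i<0$. They are disjoint, $s\leq4$, and $C_i^2\in\{-1,-4\}$. There are integers $k_i\geq0$ with $\delta\cdot C_i=-(k_i+\frac12)\sqrt{-C_i^2}$, and
\[
h^0(A,L\otimes I_p^m)=\chi(L)-\binom{m+1}{2}+\sum_{i=1}^s\binom{k_i+1}{2}.
\]
\end{enumerate}
\end{thm}

The answer depends only on $m$ and on the lattice $\NS(A)$ together with the class of $L$ (Remark~\ref{lattice}). Our method also controls special points. We call $p$ a \emph{center of symmetry} of $L$ if $t_p^*L$ is symmetric. There are $16\chi(L)^2$ such points, and they are the points at which eigenvalue counts as in \cite{Bau98,HMM} take place.

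\begin{thm}\label{special}
In the setting of Theorem~\ref{main}, let $p$ be any point that is not a center of symmetry of $L$.
\begin{enumerate}[(a)]
\item If $\varepsilon(L)\geq m+\frac12$, then $H^1(A,L\otimes I_p^m)=0$, that is, $L$ generates $(m-1)$-jets at $p$.
\item If $\delta$ is not pseudoeffective, then no curve in $|L|$ has multiplicity at least $m$ at $p$.
\item If the general value of $h^0(A,L\otimes I_p^m)$ is positive, then the value at $p$ exceeds it by at most the number of indices $i$ with $C_i^2=-1$.
\end{enumerate}
\end{thm}

In Picard rank $1$, these results become closed formulas. Suppose that $L$ has type $(1,d)$ and generates $\NS(A)$. If $2d$ is a square, we set $\varepsilon=\mu=\sqrt{2d}$. Otherwise, we let $(x,y)$ be the smallest positive solution of $x^2-2dy^2=1$, and set $\varepsilon=2dy/x$ and $\mu=x/y$.

\begin{thm}\label{rankone}
With this notation, let $n\geq1$, $m\geq0$ and $t=m+\frac12$. Then $t\neq n\varepsilon$, and:
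\begin{enumerate}[(a)]
\item For general $p\in A$,
\[
h^0(A,L^n\otimes I_p^m)=
\begin{cases}
dn^2-\binom{m+1}{2}&\text{if }t<n\varepsilon,\\
d\,(nx-ty)^2&\text{if }n\varepsilon<t\leq n\mu,\\
0&\text{if }t>n\mu.
\end{cases}
\]
\item At every point that is not a center of symmetry of $L^n$, the first and third values are exact, and the second is exceeded by at most $1$.
\item The largest multiplicity of a point on a curve in $|L^n|$ is $\lfloor n\mu\rfloor$, with one exception: if $2d$ is not a square, $y$ is even and $n$ is an odd multiple of $y$, then it is $n\mu-1$.
\end{enumerate}
\end{thm}

The proofs rest on the fact that $\iota$ fixes $E$ pointwise. If a line bundle $M$ on $Y$ is not symmetric, we can glue $M$ to $\iota^*M$ along $E$. The result is a rank $2$ bundle with slope $M-\frac12K_Y$ that is semistable for every polarization. We apply the Bogomolov--Reider method \cite{Rei} to this bundle in place of $M-K_Y$, and so gain half of the canonical class over Kodaira vanishing. By Riemann--Roch, this is the gain that an exact answer requires.

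Finally, we turn to the isomorphism $\Psi:K_{d-1}A\to K_{\hat A}(0,\hat l,-1)$ of Yoshioka \cite{Yos}, which sends a $d$-point $Z$ to a sheaf on a curve $C_Z\subset\hat A$. In \cite{HMM}, the fibers of $\Psi(Z)$ are bounded below by a difference of eigenvalues, and the isolated fixed points of $\iota$ are analyzed for $d=4$. A short argument with the same tools as in our first section answers all three parts of \cite[Question~1]{HMM}.

\begin{thm}\label{fixed}
Let $A$ have Picard rank $1$ and a symmetric polarizing line bundle of type $(1,d)$, $d\geq2$. If $Z\in K_{d-1}A$ is an isolated fixed point of $\iota$, then:
\begin{enumerate}[(a)]
\item The normalization of $C_Z$ is hyperelliptic.
\item The curve $C_Z$ is smooth outside $\hat A[2]$.
\item At each point of $\hat A[2]$, the eigenvalue bound of \cite{HMM} equals both the dimension of the fiber of $\Psi(Z)$ and the multiplicity of $C_Z$.
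\end{enumerate}
\end{thm}

In Section~\ref{sec.bg}, we collect background on symmetric line bundles, negative curves and Bogomolov's inequality. In Section~\ref{sec.V}, we define the rank $2$ bundle and prove the vanishing theorem. In Section~\ref{sec.main}, we analyze restrictions to negative curves and prove Theorems~\ref{main} and~\ref{special}. Section~\ref{sec.one} treats Picard rank $1$, proving Theorems~\ref{rankone} and~\ref{fixed}, and closes with two questions.

\section{Background on abelian surfaces and their blow-ups}\label{sec.bg}

\subsection{The blow-up and the Kummer surface}
Let $A$ be a complex abelian surface with identity $e$. From now on, $\beta:Y\to A$ is the blow-up of $e$. Then $K_Y=E$ and $\NS(Y)=\NS(A)\oplus\Z E$. We often write line bundles additively and use the same letter for a line bundle and its class. The involution $\iota$ lifts to $Y$, where its fixed locus consists of $E$ and $15$ isolated points. It acts trivially on $\NS(Y)$ and by inversion on $\Pic^0(Y)$. A line bundle $M$ is \emph{symmetric} if $\iota^*M\simeq M$, and every class in $\NS(Y)$ contains exactly $16$ symmetric line bundles. If $M$ is not symmetric, then $M^{-1}\otimes\iota^*M$ is a nontrivial element of $\Pic^0$, and so has no cohomology.

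We write $X\to Y$ for the blow-up of the $15$ isolated fixed points and $\pi:X\to S=X/\iota$ for the double cover of the Kummer K3 surface.

We fix an ample class $H$ on $A$ and call $w\cdot\beta^*H$ the \emph{degree} of $w\in\NS(Y)_{\R}$. The positive cone $K^+$ consists of the classes of positive square and positive degree; these are big. If $M$ has positive degree, then $h^2(M)=h^0(E-M)=0$. For any line bundle $M$ we set
\[
\delta_M:=M-\tfrac12E,
\]
and we omit the subscript when $M$ is clear. By Riemann--Roch, for any curve $C\subset Y$,
\begin{equation}\label{RR}
\delta_M^2=2\chi(M)-\tfrac14,\qquad \chi(M|_C)=\delta_M\cdot C-\tfrac12C^2.
\end{equation}

\subsection{Quadratic forms and effective classes}\label{sec.qf}
We recall the following from \cite[\S4.7]{BL} and \cite[\S1.2]{HMM}. A symmetric line bundle $N$ on $A$ determines a quadratic form $q_N:A[2]\to\{\pm1\}$, which records the action of $\iota$ on the fibers of $N$. If $D\in|N|$ is symmetric, then $q_N(a)=(-1)^{\mult_aD-\mult_eD}$. Tensoring $N$ with the line bundle $\cP_z$ given by $z\in\hat A[2]$ multiplies $q_N$ by the character $e_2(-,z)$. The form $q_N$ is itself a character exactly when the class of $N$ lies in $2\NS(A)$, and then it takes the value $-1$ at $0$ or $8$ points. Otherwise it takes this value at $4$, $6$, $8$, $10$ or $12$ points.

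Let $M$ be a symmetric line bundle on $Y$, linearized so that $\iota$ acts trivially on $M|_E$. Let $f(M)$ be the number of isolated fixed points at which $\iota$ acts on $M$ by $-1$. In the holomorphic Lefschetz formula, each isolated point contributes $\pm\frac14$ and $E$ contributes $\frac14(2M\cdot E+1)$. Hence the Euler characteristic of the invariant part of the cohomology is
\begin{equation}\label{chiplus}
\chi^+(M)=\tfrac14\bigl(M^2-f(M)\bigr)+2.
\end{equation}
Part (b) of the next lemma is the construction of Bauer and Szemberg \cite[Appendix]{Bau98}.

\begin{lemma}\label{effective}
Let $w\in\NS(Y)$ have positive degree.
\begin{enumerate}[(a)]
\item If $w^2\geq0$, then $w$ is the class of an effective divisor.
\item If $w^2=-1$, then $2w$ is the class of an effective divisor.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $h^2$ vanishes, it is enough to find a symmetric line bundle with $\chi^+>0$ in the given class.

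(a) At each isolated fixed point, the sign is $-1$ for $8$ of the $16$ symmetric line bundles of class $w$. The average of $f$ is therefore $\frac{15}{2}$, and one of them has $f\leq7$.

(b) If $M$ is symmetric of class $w$, then $f(2M)=0$ and $\chi^+(2M)=1$.
\end{proof}

\subsection{Negative curves and Zariski decompositions}\label{sec.zar}
By a \emph{negative curve} we mean an integral curve $C\subset Y$ with $C^2<0$. Its class spans an extremal ray of the pseudoeffective cone and is not big. The possible values of $C^2$ are known (cf.~\cite{Bau99}, \cite[Prop.~1.3]{BS}). We include the argument because we need the parity statements.

\begin{lemma}\label{negative}
Let $C\neq E$ be a negative curve. Then $\iota(C)=C$, and the strict transform of $C$ in $X$ is $\pi^*R$ for a smooth rational curve $R\subset S$. Furthermore, one of the following holds:
\begin{enumerate}[(i)]
\item $C^2=-1$, the curve $C$ passes through exactly three isolated fixed points and is smooth there, and $C\not\equiv E \bmod 2\NS(Y)$;
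\item $C^2=-4$ and $C\in2\NS(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $C\cdot\iota(C)=C^2<0$, the curve is symmetric. Its strict transform is not in the ramification divisor of $\pi$, so it equals $\pi^*R$ for an integral curve $R$. Let $m_a=\mult_a\beta(C)$ for $a\in A[2]$. Then $2R^2=C^2-\sum_{a\neq e}m_a^2<0$. By adjunction, $R\simeq\P^1$ and $R^2=-2$, so that
\[
\sum_{a\neq e}m_a^2=C^2+4\leq3.
\]
At most four of the $m_a$ are therefore odd, and by \S\ref{sec.qf} their number is $0$ or $4$. If it is $0$, then $m_a=0$ for $a\neq e$, the multiplicity $m_e$ is even and the quadratic form of $\beta(C)$ is trivial. This is case (ii). If it is $4$, then three of the $m_a$ with $a\neq e$ equal $1$ and the quadratic form is not a character. Thus $\beta(C)\notin2\NS(A)$, and we are in case (i).
\end{proof}

For any negative curve $C$, including $E$, we set $u_C:=C/\sqrt{-C^2}$. This is an integral class of square $-1$. Since $u_C\cdot E\equiv u_C^2\bmod2$, we have
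\begin{equation}\label{half}
\delta_M\cdot u_C\in\tfrac12+\Z\quad\text{for every line bundle }M.
\end{equation}

Recall that a pseudoeffective class has a Zariski decomposition $P+N$, where $P$ is nef, $N$ is effective with negative definite support, and $P$ is orthogonal to the components of $N$. Its volume is $P^2$ \cite[\S2.3.E]{Laz}. A class that is not pseudoeffective has volume $0$.

\begin{lemma}\label{zariski}
Suppose that $\delta=\delta_M$ is pseudoeffective. Let $C_1,\ldots,C_s$ be the components of its negative part, and let $u_i=u_{C_i}$.
\begin{enumerate}[(a)]
\item The $C_i$ are disjoint, $s\leq4$, and $\delta=P+\sum(k_i+\frac12)u_i$ for integers $k_i\geq0$. The $C_i$ are exactly the integral curves on which $\delta$ is negative.
\item If $P^2>0$, then the $C_i$ are the only integral curves orthogonal to $P$.
\item The integer $h(M):=\chi(M)+\sum\binom{k_i+1}{2}$ satisfies $\vol(\delta)=P^2=2h(M)+\frac14(s-1)$.
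\end{enumerate}
\end{lemma}

\begin{proof}
Two independent vectors of square $-1$ in a negative definite lattice are orthogonal, by the Cauchy--Schwarz inequality.

(a) It follows that the $u_i$ are orthogonal, and the coefficient of $u_i$ is $-\delta\cdot u_i$, which lies in $\frac12+\Z$ by \eqref{half}. By the Hodge index theorem, $s\leq\rho(A)\leq4$. Any curve on which $\delta$ is negative is a component of the negative part.

(b) The lattice $P^\perp$ is negative definite. Another integral curve $C$ in it would be negative and orthogonal to all the $u_i$. Then $\delta\cdot u_C=0$, contradicting \eqref{half}.

(c) This follows from $P^2=\delta^2+\sum(k_i+\frac12)^2$ and \eqref{RR}.
\end{proof}

We set $h(M):=0$ if $\delta_M$ is not pseudoeffective. In all cases $|h(M)-\frac12\vol(\delta_M)|\leq\frac38$. So $h(M)$ is the integer nearest to $\frac12\vol(\delta_M)$, and in particular $h(M)\geq0$.

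\begin{rmk}\label{lattice}
By Lemmas~\ref{effective} and~\ref{negative}, a class in the closure of $K^+$ is nef exactly when it is nonnegative on $E$ and on all integral classes of square $-1$ and positive degree. Hence the nef cone, and with it $h(M)$, can be read off from the lattice $\NS(A)$.
\end{rmk}

\subsection{Bogomolov's inequality}
For a torsion-free sheaf $F$ on $Y$, we set
\[
\Delta(F):=\frac{c_1(F)^2}{\rk F}-2\ch_2(F).
\]

\begin{thm}[{Bogomolov, see \cite[Thm.~7.3.3]{HL}}]\label{bogomolov}
If $\Delta(F)<0$, then there is a saturated subsheaf $F'\subset F$ with $0<\rk F'<\rk F$ such that
\[
\frac{c_1(F')}{\rk F'}-\frac{c_1(F)}{\rk F}\in K^+.
\]
\end{thm}

Let $P$ be a nef rational class with $P^2>0$. It is positive on $K^+$, so every sheaf that is slope semistable with respect to $P$ has $\Delta\geq0$. Harder--Narasimhan filtrations with respect to $P$ exist just as in the ample case \cite[\S2]{GKP}.

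\section{Definition of $V_M$ and a vanishing theorem}\label{sec.V}

\subsection{The bundle $V_M$}
Since $\iota$ is the identity on $E$, there is a canonical isomorphism $(\iota^*M)|_E\simeq M|_E$ for every line bundle $M$ on $Y$.

\begin{defn}
We define $V=V_M$ by the exact sequence
\begin{equation}\label{defV}
0\to V\to M\oplus\iota^*M\to M|_E\to0,
\end{equation}
where the map on the right is the difference of the two restrictions.
\end{defn}

The sheaf $V$ is an extension of $M$ by $\iota^*M(-E)$. It is therefore a vector bundle with
\begin{equation}\label{chern}
c_1(V)=2\delta,\qquad c_2(V)=\delta^2+\tfrac14,\qquad 2\ch_2(V)=2\delta^2-\tfrac12.
\end{equation}
We will use two properties of $V$. The first is that it detects the cohomology of $M$.

\begin{prop}\label{detect}
If $H^1(Y,M)\neq0$, then $\Ext^1(V,\O_Y)\neq0$.
\end{prop}

\begin{proof}
The bundle $W=M\oplus\iota^*M$ has a linearization that exchanges the summands, and $V$ is the subsheaf of sections whose restriction to $E$ lies in the invariant eigenbundle $W^+\subset W|_E$. Thus $V/W(-E)=W^+$, and we have an equivariant exact sequence
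\[
0\to W\to V(E)\to W^+\otimes\O_E(E)\to0.
\]
The involution acts by $-1$ on the normal bundle $\O_E(E)$, so the last term has no invariant cohomology. Taking invariants gives
\[
H^1(V(E))^\iota\simeq H^1(W)^\iota\simeq H^1(M).
\]
By Serre duality, $H^1(V(E))$ is dual to $\Ext^1(V,\O_Y)$.
\end{proof}

The second property is a strong form of semistability.

\begin{prop}\label{stable}
Suppose that $M$ is not symmetric. If a line bundle $D$ has a nonzero map to $V$, then $\delta-D$ is pseudoeffective. In particular, $V$ is semistable with respect to every nef and big class.
\end{prop}

\begin{proof}
Saturating $D$ adds an effective divisor to it, so we may assume that $V/D$ is torsion-free. Then $c_2(V)=D\cdot(2\delta-D)+\ell$ for some $\ell\geq0$. By \eqref{chern}, the integral class $w=2(\delta-D)$ satisfies $w^2=4\ell-1\geq-1$.

One of the two maps $D\to M$ and $D\to\iota^*M$ is nonzero. If $\Gamma$ is its divisor of zeros, then $w=2\Gamma-E$. If $\Gamma$ has positive degree, then $w$ is pseudoeffective by Lemma~\ref{effective}. If $\Gamma$ is a positive multiple of $E$, then so is $w$.

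It remains to exclude $\Gamma=0$. In that case one of the two maps is an isomorphism. The other is zero, because $M$ and $\iota^*M$ are numerically equivalent but not isomorphic. So the two maps do not agree along $E$, which contradicts \eqref{defV}.
\end{proof}

\begin{cor}\label{psef}
If $M$ is not symmetric and $H^0(Y,M)\neq0$, then $\delta$ is pseudoeffective.
\end{cor}

\begin{proof}
A nonzero section $\sigma$ of $M$ gives the nonzero section $(\sigma,\iota^*\sigma)$ of $V$.
\end{proof}

\subsection{The vanishing theorem}
When $s=0$, the following theorem says that $H^1(M)=0$ if $M$ is not symmetric and $M-\frac12K_Y$ is nef. The extra generality is what we need after removing negative curves from a linear system.

\begin{thm}\label{vanishing}
Let $M$ be a non-symmetric line bundle on $Y$ with $\chi(M)\geq1$. Let $P$ be a nef class with $P^2>0$, let $C_1,\ldots,C_s$ be all the integral curves orthogonal to $P$, and let $u_i=u_{C_i}$. Suppose that
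\[
\delta_M=P+\tfrac12\sum_{i=1}^s\sigma_iu_i,\qquad\sigma_i\in\{\pm1\},
\]
where $\sigma_i=-1$ whenever $C_i^2=-1$. Then $H^1(Y,M)=0$.
\end{thm}

\begin{proof}
As in Lemma~\ref{zariski}, the classes $P,u_1,\ldots,u_s$ are pairwise orthogonal. Hence
\[
2P\in\NS(Y),\qquad 2\delta\cdot u_i=-\sigma_i,\qquad P^2=\delta^2+\tfrac s4\geq\delta^2\geq\tfrac74.
\]
Suppose that $H^1(M)\neq0$. By Proposition~\ref{detect}, there is a non-split extension
\[
0\to\O_Y\to\cE\to V\to0.
\]
By \eqref{chern}, $\Delta(\cE)=\frac12-\frac23\delta^2<0$, so $\cE$ is not semistable with respect to $P$. Let $G_1,\ldots,G_n$ be its Harder--Narasimhan factors, with ranks $r_j\leq2$ and first Chern classes $\gamma_j$. We set
\[
a_j=\frac{\gamma_j\cdot P}{r_jP^2},\qquad T_i=\sum_{j=1}^n\frac{(\gamma_j\cdot u_i)^2}{r_j}.
\]
In this normalization, $\O_Y$ and $V$ are semistable of slopes $0$ and $1$, by Proposition~\ref{stable}. Therefore
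\[
1\geq a_1>\cdots>a_n\geq0,\qquad\sum_j r_ja_j=2,\qquad a_n<\tfrac23.
\]

The Hodge index theorem gives $\gamma_j^2\leq(\gamma_j\cdot P)^2/P^2-\sum_i(\gamma_j\cdot u_i)^2$. Combining this with $\Delta(G_j)\geq0$, we obtain
\[
2P^2-\tfrac12(s+1)=2\ch_2(\cE)\leq\sum_j\frac{\gamma_j^2}{r_j}\leq P^2\sum_jr_ja_j^2-\sum_iT_i,
\]
or equivalently
\[
P^2\sum_jr_ja_j(1-a_j)+\sum_i\bigl(T_i-\tfrac12\bigr)\leq\tfrac12.
\]
For each $i$, the integers $\gamma_j\cdot u_i$ sum to $-\sigma_i\neq0$, so $T_i\geq\frac12$. All terms on the left are thus nonnegative, and we conclude that
\begin{equation}\label{budget}
P^2\sum_jr_ja_j(1-a_j)\leq\tfrac12\qquad\text{and}\qquad T_i\leq1\ \text{ for all }i.
\end{equation}

We next show that $G_n$ has rank $1$ and slope $0$. Write $a=a_n$. If $r_n=2$, then $a=1-\frac12a_1$ lies in $[\frac12,\frac23)$. Then $2a(1-a)P^2>\frac49\cdot\frac74>\frac12$, contradicting \eqref{budget}. So $r_n=1$, and $\sum_{j<n}r_j(1-a_j)=a$. In particular $a_j\geq1-a$ for $j<n$, and hence
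\[
\sum_jr_ja_j(1-a_j)\geq2a(1-a).
\]
By \eqref{budget}, the number $b=\gamma_n\cdot P=aP^2\in\frac12\Z$ satisfies $b(1-a)\leq\frac14$. Since $1-a>\frac13$, we have $b=0$ or $b=\frac12$. If $b=\frac12$, then $a\leq\frac27$ and $b(1-a)\geq\frac5{14}>\frac14$. Hence $b=0$.

As $V$ is semistable of slope $1$, the sheaf $G_n$ is not a quotient of $V$. So the composition $\O_Y\to\cE\to G_n$ is nonzero, and $G_n^{\vee\vee}\simeq\O_Y(B)$ for an effective divisor $B$. If $B$ were zero, then $\cE\to G_n^{\vee\vee}$ would split the extension. Since $B\cdot P=0$, the divisor $B$ is a nonzero combination of the $C_i$. Choose a component $C_i$ of $B$.

If $C_i^2=-4$, then $B\cdot u_i\leq-2$, and $T_i\geq4$. If $C_i^2=-1$, then $B\cdot u_i\leq-1$, whereas $\sum_j\gamma_j\cdot u_i=1$. So $\gamma_j\cdot u_i\neq0$ for some $j<n$, and $T_i\geq\frac32$. Both cases contradict \eqref{budget}.
\end{proof}

\section{Base curves and proof of Theorems~\ref{main} and~\ref{special}}\label{sec.main}

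\subsection{Restriction to negative curves}
The negative curves in $Y$ can have arbitrarily large genus. We show that, for the restrictions of a general line bundle, they nevertheless behave like rational curves: there are no sections unless the Euler characteristic is positive. By \eqref{RR} and \eqref{half}, $\chi(M|_C)$ is odd when $C^2=-4$, so it can vanish only if $C^2=-1$.

\begin{prop}\label{restrict}
Let $M$ be a non-symmetric line bundle on $Y$, and let $C$ be a negative curve.
\begin{enumerate}[(a)]
\item If $\chi(M|_C)<0$, then $h^0(M|_C)=0$.
\item If $\chi(M|_C)=0$, then $h^0(M|_C)\leq1$.
\item If $\chi(M|_C)=0$ and $M$ is general in its class, then $h^0(M|_C)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
All statements are clear for $E\simeq\P^1$, so we assume that $C\neq E$.

(a), (b) Let $\tau$ be a nonzero section of $M|_C$. The sequence \eqref{defV} remains exact on $C$, and $\iota$ acts trivially on the scheme $C\cap E$. Hence $(\tau,\iota^*\tau)$ is a section of $V|_C$. Wedging with it gives a nonzero map $V\to(\det V)|_C$. Let $F$ be the kernel of this map and $\ell$ the length of its cokernel. Then $c_1(F)=2\delta-C$ and
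\[
2\ch_2(F)=2\delta^2-\tfrac12-4\delta\cdot C+C^2+2\ell.
\]
Using \eqref{RR}, we find
\[
\Delta(F)=2\chi(M|_C)-2\ell+\tfrac12(1+C^2).
\]
If $\Delta(F)<0$, then Theorem~\ref{bogomolov} gives a line bundle $D\subset V$ with $2D-2\delta+C\in K^+$. By Proposition~\ref{stable}, the class $C=(2D-2\delta+C)+2(\delta-D)$ is then big, which is impossible. Hence $\chi(M|_C)\geq\ell\geq0$, proving (a).

In case (b), the curve $C$ passes through an isolated fixed point, by Lemma~\ref{negative}. If $h^0(M|_C)\geq2$, we may choose $\tau$ to vanish at this point. Then $\iota^*\tau$ vanishes there too, so $\ell\geq1$, a contradiction.

(c) We pull $M$ back to $X$ and consider the rank $2$ bundle $\cW=\pi_*M$ on $S$. The ramification divisor of $\pi$ is $K_X$, the sum of the $16$ exceptional curves. The natural map $\pi^*\cW\to M\oplus\iota^*M$ identifies $\pi^*\cW$ with the sheaf of pairs of sections that agree along this divisor. So $\pi^*\cW$ coincides with $V$ on the open set where $X\to Y$ is an isomorphism, and there is an exact sequence
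\[
0\to\iota^*M(-K_X)\to\pi^*\cW\to M\to0.
\]
Since $M$ is not symmetric, Serre duality gives $\Ext^i(\iota^*M(-K_X),M)=0$ for all $i$. Therefore $\pi_*$ induces an isomorphism
\[
H^1(X,\O_X)=\Ext^1_X(M,M)\xrightarrow{\ \sim\ }\Ext^1_X(\pi^*\cW,M)=H^1(S,\sEnd\cW).
\]
In other words, every first-order deformation of $\cW$ comes from one of $M$.

Suppose that $h^0(M|_C)=1$ for general $M$, and let $R\simeq\P^1$ be as in Lemma~\ref{negative}. Since $\pi^*R\simeq C$, we have $\cW|_R=\pi_*(M|_C)\simeq\O\oplus\O(-2)$. This splitting type is constant near a general $M$. By the previous paragraph, the restriction map $H^1(\sEnd\cW)\to H^1(\sEnd\cW|_R)$ is zero. Passing to trace-free endomorphisms, we obtain
\[
0\neq H^1(\sEnd_0\cW|_R)\hookrightarrow H^2\bigl(\sEnd_0\cW(-R)\bigr)\simeq H^0\bigl(\sEnd_0\cW(R)\bigr)^\vee.
\]
So there is a nonzero trace-free map $\cW\to\cW(R)$. Its pullback gives a nonzero trace-free map $\varphi:V\to V(C)$, which is defined outside $15$ points and hence on all of $Y$.

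Since $h^0(\O_Y(2C))=1$, the rational function $\det\varphi$ is constant. So $\varphi$ has a constant eigenvalue $\lambda$, and $\varphi-\lambda:V\to V(C)$ has generic rank $1$. Its kernel is a line bundle $D_1\subset V$. The double dual of its image, twisted by $-C$, is a line bundle $D_2\subset V$ of class $2\delta-D_1-C$. By Proposition~\ref{stable}, the classes $w_j=2(\delta-D_j)$ are pseudoeffective, and $w_1+w_2=2C$. As $C$ is extremal and $C^2=-1$, the class $w_1$ is an integer multiple of $C$. But $w_1\equiv E\not\equiv0\bmod2\NS(Y)$. Hence $C\equiv E\bmod2\NS(Y)$, which contradicts Lemma~\ref{negative}.
\end{proof}

We can now remove the negative part of $\delta_M$ from the linear system.

\begin{lemma}\label{strip}
Suppose that $M$ is not symmetric and $\delta_M$ is pseudoeffective. In the notation of Lemma~\ref{zariski}, let
\[
M_0=M-\sum_in_iC_i,\qquad n_i=
\begin{cases}
k_i+1&\text{if }C_i^2=-1,\\
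\lceil k_i/2\rceil&\text{if }C_i^2=-4.
\end{cases}
\]
\begin{enumerate}[(a)]
\item The line bundle $M_0$ is not symmetric, $\chi(M_0)=h(M)$, and $\delta_{M_0}=P+\frac12\sum\sigma_iu_i$ with $\sigma_i=\pm1$, where $\sigma_i=-1$ if $C_i^2=-1$.
\item For $C_i^2=-1$, the line bundle $\xi_i=(M-k_iC_i)|_{C_i}$ has $\chi(\xi_i)=0$, and
\[
h^0(M_0)\leq h^0(M)\leq h^0(M_0)+\sum_{C_i^2=-1}h^0(\xi_i).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The $C_i$ are symmetric, so $M_0$ is not. The coefficient of $u_i$ in $\delta_{M_0}$ is $\frac12$ if $C_i^2=-4$ and $k_i$ is even, and it is $-\frac12$ otherwise. Then $2\chi(M_0)=P^2-\frac s4+\frac14=2h(M)$, by \eqref{RR} and Lemma~\ref{zariski}(c).

(b) Since the $C_i$ are disjoint, $M/M_0$ has a filtration with quotients $(M-jC_i)|_{C_i}$ for $0\leq j<n_i$. By \eqref{RR}, the Euler characteristic of such a quotient is $j-k_i$ if $C_i^2=-1$, and $4j+1-2k_i$ if $C_i^2=-4$. It is negative except for the quotients $\xi_i$, so we conclude by Proposition~\ref{restrict}(a).
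\end{proof}

\subsection{Systems of small volume}
Theorem~\ref{vanishing} does not apply when $h(M)=0$. For that case we intersect a curve with its image under $\iota$.

\begin{prop}\label{small}
If the general line bundle $M$ in a given class has a nonzero section, then $\vol(\delta_M)\geq\frac74$.
\end{prop}

\begin{proof}
There are countably many symmetric line bundles $D$ on $Y$. We may therefore choose a non-symmetric $M$ such that, for each such $D$, the number $h^0(M-D)$ is minimal among the line bundles in the class of $M-D$.

Write a member of $|M|$ as $D+\Gamma$, where $D$ is its largest symmetric subdivisor. Then $N=\O_Y(\Gamma)$ is not symmetric, and $\Gamma$ has no component in common with $\iota(\Gamma)$. In particular $\Gamma\neq0$ and $\Gamma$ does not contain $E$, so $h^2(N)=0$.

By the choice of $M$, the function $h^0$ is constant near $N$ in $\Pic(Y)$. So the section defining $\Gamma$ extends to all first-order deformations of $N$, which means that it induces the zero map $H^1(\O_Y)\to H^1(N)$. From $0\to\O_Y\to N\to N|_\Gamma\to0$ and duality on $\Gamma$, we get
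\[
h^1(N)+1=h^1(N|_\Gamma)=h^0(\O_\Gamma(E)).
\]
Since $\iota$ fixes $E$ pointwise, $\Gamma\cap E=\iota(\Gamma)\cap E$ as schemes. Thus $E|_\Gamma\leq\iota(\Gamma)|_\Gamma$ as effective Cartier divisors on $\Gamma$. As $\O_Y(\iota(\Gamma)-\Gamma)$ has no cohomology, it follows that
\[
h^0(\O_\Gamma(E))\leq h^0(\O_\Gamma(\iota(\Gamma)))=h^0(\O_Y(\iota(\Gamma)))=h^0(N).
\]
Hence $\chi(N)\geq1$. By \eqref{RR}, $\delta_N\in K^+$, and $\vol(\delta_M)\geq\vol(\delta_N)\geq\delta_N^2\geq\frac74$.
\end{proof}

\subsection{Proof of Theorems~\ref{main} and~\ref{special}}
We first state the result for all line bundles on $Y$.

\begin{thm}\label{onY}
Let $M$ be a non-symmetric line bundle on $Y$.
\begin{enumerate}[(a)]
\item If $h(M)\geq1$, then $h(M)\leq h^0(M)\leq h(M)+\#\{i\mid C_i^2=-1\}$.
\item If $M$ is general in its class, then $h^0(M)=h(M)$.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose first that $h(M)\geq1$. By Lemma~\ref{zariski}, $P^2>0$ and the $C_i$ are all the integral curves orthogonal to $P$. By Lemma~\ref{strip}(a), Theorem~\ref{vanishing} applies to $M_0$, so $h^1(M_0)=0$. The class $\delta_{M_0}$ has positive square and meets $P$ positively, so it lies in $K^+$. Thus $M_0$ has positive degree and $h^2(M_0)=0$. It follows that $h^0(M_0)=\chi(M_0)=h(M)$. Now (a) and (b) follow from Lemma~\ref{strip}(b), together with parts (b) and (c) of Proposition~\ref{restrict}, respectively.

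If $h(M)=0$, then $\vol(\delta_M)\leq\frac34$, and (b) follows from Proposition~\ref{small}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{special}]
Let $M=\beta^*t_p^*L-mE$. Then $\delta_M=\delta$ and $H^i(Y,M)\simeq H^i(A,L\otimes I_p^m)$ for all $i$. Since $L$ is ample, $p\mapsto M$ is a finite surjection onto the variety of line bundles in the class of $M$. The bundle $M$ is symmetric exactly when $p$ is a center of symmetry of $L$.

Theorem~\ref{main} now follows from Theorem~\ref{onY}(b) and Lemma~\ref{zariski}. Parts (b) and (c) of Theorem~\ref{special} are Corollary~\ref{psef} and Theorem~\ref{onY}(a). If $\varepsilon(L)\geq m+\frac12$, then $\delta$ is nef, so $s=0$, and $\delta^2\geq0$ forces $\chi(M)\geq1$ by \eqref{RR}. Theorem~\ref{onY}(a) then gives $h^0(M)=\chi(M)$. Since $h^2(M)=0$, this proves Theorem~\ref{special}(a).
\end{proof}

\begin{rmk}
A general point of multiplicity $m$ therefore fails to impose the expected number of conditions exactly when $h(M)\geq1$ and some $k_i\geq1$. In that case $C_i$ is a base curve of the system.

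At the centers of symmetry, the problem is of a more classical kind. There $\pi_*M$ splits into two line bundles on the K3 surface $S$, whose spaces of sections are the two eigenspaces of $H^0(M)$.
\end{rmk}

\section{The Picard rank $1$ case}\label{sec.one}

In this section, $L$ has type $(1,d)$ and generates $\NS(A)$. We also write $L$ for $\beta^*L$.

\subsection{Proof of Theorem~\ref{rankone}}
We first recall Bauer's description of the cones of $Y$ \cite{Bau99}. If $2d$ is a square, the only integral classes of square $-1$ are $\pm E$, so $E$ is the only negative curve.

Otherwise, let $u=yL-xE$. By Lemma~\ref{effective}, $u$ is pseudoeffective, and since $u^2<0$ it is negative on some negative curve $C\neq E$. The class $u_C=y'L-x'E$ gives a positive solution of Pell's equation. The pseudoeffective cone is spanned by $E$ and $C$, so $x'/y'\geq x/y$. As $(x'/y')^2=2d+1/y'^2$, the minimality of $y$ forces $u_C=u$.

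In both cases, a class $nL-tE$ with $t\geq0$ is nef exactly when $t\leq n\varepsilon$, and pseudoeffective exactly when $t\leq n\mu$.

\begin{lemma}\label{parity}
Suppose that $2d$ is not a square. Then $C=2u$ if $y$ is even, and $C=u$ if $y$ is odd.
\end{lemma}

\begin{proof}
The number $x$ is odd. If $y$ is even, then $u\equiv E\bmod2\NS(Y)$, so $C=2u$ by Lemma~\ref{negative}. If $y$ is odd, then $4\mid d$, and the pairing on $A[2]$ defined by $yL$ has rank $2$. So there is a symmetric line bundle $N$ of class $yL$ for which $q_N$ takes the value $-1$ at $12$ points. Since $x$ is odd, $f(\beta^*N-xE)=3$, and \eqref{chiplus} shows that $u$ is effective. As $u\cdot C<0$, the class $u-C$ is effective too, and so $C=u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rankone}]
Let $\delta=nL-tE$. We have $t\neq n\varepsilon$: this is clear if $2d$ is a square, and otherwise $\delta\cdot u\neq0$ by \eqref{half}.

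(a), (b) The first and third ranges are covered by parts (a) and (b) of Theorem~\ref{special}. In the second range $s=1$, and
\[
2h(M)=P^2=\delta^2+(\delta\cdot u)^2=2dn^2-t^2+(2dny-tx)^2=2d(nx-ty)^2.
\]
This proves (a). If $t<n\mu$, then (b) follows from Theorem~\ref{special}(c).

If $t=n\mu$, then $(2m+1)y=2nx$, so $y$ is even and $C=2u$. By Lemma~\ref{strip}, $h^0(M)=h^0(M_0)$, where $\delta_{M_0}=\pm\frac12u$. If the sign is negative, then $h^0(M_0)=0$ by Corollary~\ref{psef}. If it is positive, the same corollary gives $h^0(M_0-C)=0$, so $h^0(M_0)\leq h^0(M_0|_C)$. Here $\chi(M_0|_C)=1$, and $h^1(M_0|_C)=0$ by duality and Proposition~\ref{restrict}(a), applied to $E+C-M_0$. Hence $h^0(M)\leq1$.

(c) Every line bundle in the class of $L^n$ is a translate of $L^n$. So we must decide which classes $w=nL-mE$ with $0\leq m\leq n\mu$ are effective. If $w$ is nef, it is effective by Lemma~\ref{effective}(a). Otherwise, $w=P+ju$, where $j=-w\cdot u>0$ and $P$ is an integral nef class orthogonal to $u$. The class $P$ is zero or effective, so $w$ is effective if $C=u$ or if $j$ is even.

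Suppose that $C=2u$ and $j$ is odd. If $P\neq0$, then $(P+u)^2=P^2-1\geq0$, and $w=(P+u)+\frac{j-1}{2}C$ is again effective by Lemma~\ref{effective}(a). If $P=0$, then an effective divisor of class $w=ju$ would be a multiple of $C$, which is impossible. By Lemma~\ref{parity}, this last case is the stated exception.
\end{proof}

\begin{example}
Let $(A,\Theta)$ be principally polarized, so that $(x,y)=(3,2)$. At a general point,
\[
h^0(\O_A(n\Theta)\otimes I_p^m)=
\begin{cases}
n^2-\binom{m+1}{2}&\text{if }6m+3<8n,\\
(3n-2m-1)^2&\text{if }8n<6m+3\leq9n,\\
0&\text{if }6m+3>9n.
\end{cases}
\]
For $(n,m)=(6,8)$ the expected value is $0$ and the true value is $1$. The unique curve is the sum of the curve of class $4\Theta$ with a $6$-tuple point at $p$ and a curve of class $2\Theta$ with a double point at $p$. For $(n,m)=(12,16)$ the expected value is $8$ and the true value is $9$.
\end{example}

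\subsection{Analysis of isolated fixed points}
We now take $L$ to be symmetric and $d\geq2$, and we recall the setting of \cite[\S\S2--3]{HMM}. The generalized Kummer variety $K_{d-1}A$ is a fiber of the Albanese map $\Hilb^d_A\times\hat A\to A\times\hat A$. For $Z\in K_{d-1}A$, the sheaf $\Psi(Z)$ is the shifted Fourier--Mukai transform of $I_Z\otimes L$. It is torsion-free of rank $1$ on an integral curve $C_Z\subset\hat A$ with $C_Z^2=2d$. If $Z$ is symmetric, then so is $C_Z$. For $z\in\hat A[2]$, we compare invariant sections by setting
\[
\nu_z=h^0(L\otimes\cP_z)^+-h^0(\O_Z\otimes L\otimes\cP_z)^+.
\]
It is proven in \cite[\S3]{HMM} that
\begin{equation}\label{bound}
|\nu_z|\leq\dim\Psi(Z)\otimes k(z)\leq\mult_zC_Z.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{fixed}]
For an equivariant bounded complex $F$ on $A$ and $a\in A[2]$, let $\theta_a(F)$ be the alternating trace of $\iota$ on the derived fiber of $F$ at $a$. It is multiplicative and invariant under duality. The holomorphic Lefschetz formula reads
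\begin{equation}\label{lefschetz}
\sum_i(-1)^i\tr\bigl(\iota\mid H^i(F)\bigr)=\tfrac14\sum_{a\in A[2]}\theta_a(F).
\end{equation}
Write $\theta_a=\theta_a(I_Z)$. The involution acts trivially on the lines $\Hom(I_Z,I_Z)$ and $\Ext^2(I_Z,I_Z)\simeq H^2(\O_A)$. The space $\Ext^1(I_Z,I_Z)$ is the tangent space to $\Hilb^d_A\times\hat A$ and has dimension $2d+2$. Since $Z$ is isolated, $\iota$ acts by $-1$ on the tangent space to the fiber $K_{d-1}A$. It does so on the tangent space to the base $A\times\hat A$ as well, and hence on all of $\Ext^1(I_Z,I_Z)$. Applying \eqref{lefschetz} to $R\sHom(I_Z,I_Z)$ gives
\[
\tfrac14\sum_a\theta_a^2=2d+4.
\]
Next we apply \eqref{lefschetz} to $I_Z\otimes L\otimes\cP_z$. Both $H^0(L\otimes\cP_z)$ and $H^0(\O_Z\otimes L\otimes\cP_z)$ have dimension $d$, so the left side is $2\nu_z$. Thus $8\nu_z=\sum_a\theta_aq_L(a)e_2(a,z)$, and orthogonality of characters yields
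\[
\sum_z\nu_z^2=\tfrac14\sum_a\theta_a^2=2d+4.
\]

The strict transform of $C_Z$ in the blow-up of $\hat A[2]$ is the pullback of an integral curve $R$ on the Kummer surface of $\hat A$. By adjunction and \eqref{bound},
\[
-4\leq2R^2=2d-\sum_z(\mult_zC_Z)^2\leq2d-\sum_z\nu_z^2=-4.
\]
So equality holds in \eqref{bound} for every $z$, which proves (c). Moreover $R$ is a smooth rational curve, and the normalization of $C_Z$ is a double cover of it, which proves (a). The double cover of the Kummer surface is \'etale away from the exceptional curves, which proves (b).
\end{proof}

\subsection{Questions and remarks}
Our proof of Theorem~\ref{main} uses an involution that fixes the exceptional curve, so it does not extend to several general points. The statement of the vanishing theorem does make sense there, and for primitive classes on very general abelian surfaces the dimensions are known by \cite{Zah}.

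\begin{question}
Let $p_1,\ldots,p_r$ be very general points of an abelian surface. Does $H^1(L\otimes I_{p_1}^{m_1}\cdots I_{p_r}^{m_r})$ vanish whenever $L-\sum(m_i+\frac12)E_i$ is nef and big on the blow-up?
\end{question}

For $m=1$, Rojas \cite{Roj} and Ito \cite{Ito} study twists of $I_p^m$ by fractional powers of $L$. The equation $x^2-4dy^2=1$ then appears, which plays no role for integral twists.

\begin{question}
What is the analogue of Theorem~\ref{main} when $L$ is replaced by a semihomogeneous vector bundle? An answer would compute all the jets-separation thresholds of \cite{Alv} for abelian surfaces.
\end{question}

\begin{thebibliography}{HMM26}

\bibitem[Alv24]{Alv} N.~Alvarado, \emph{Jets-separation thresholds, Seshadri constants and higher Gauss--Wahl maps on abelian varieties}, arXiv:2407.20769.

\bibitem[Bau98]{Bau98} Th.~Bauer, \emph{Seshadri constants and periods of polarized abelian varieties}, with an appendix by Th.~Bauer and T.~Szemberg, Math. Ann. \textbf{312} (1998), 607--623.

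\bibitem[Bau99]{Bau99} Th.~Bauer, \emph{Seshadri constants on algebraic surfaces}, Math. Ann. \textbf{313} (1999), 547--583.

\bibitem[BL04]{BL} Ch.~Birkenhake and H.~Lange, \emph{Complex abelian varieties}, second ed., Springer, 2004.

\bibitem[BS20]{BS} Th.~Bauer and M.~Schmidt, \emph{Seshadri constants on principally polarized abelian surfaces with real multiplication}, arXiv:2008.09216.

\bibitem[CM08]{CM} C.~Ciliberto and R.~Miranda, \emph{Homogeneous interpolation on ten points}, arXiv:0812.0032.

\bibitem[DL03]{DL} C.~De Volder and A.~Laface, \emph{Linear systems on generic K3 surfaces}, arXiv:math/0309073.

\bibitem[GKP16]{GKP} D.~Greb, S.~Kebekus and Th.~Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016), 536--570.

\bibitem[HL10]{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, second ed., Cambridge University Press, 2010.

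\bibitem[HMM26]{HMM} K.~Honigs, G.~McDonald and P.~M.~McDonald, \emph{An approach to curves in abelian surfaces using Fourier--Mukai and quadratic forms}, arXiv:2608.23779.

\bibitem[Ito26]{Ito} A.~Ito, \emph{Remarks on basepoint-freeness thresholds of polarized abelian surfaces}, arXiv:2605.19353.

\bibitem[KLC22]{KLC} A.~L.~Knutsen and M.~Lelli-Chiesa, \emph{Genus two curves on abelian surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{55} (2022).

\bibitem[Laz04]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[Ope26]{Ope} OpenAI, \emph{Nagata's conjecture for plane curves}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem[Rei88]{Rei} I.~Reider, \emph{Vector bundles of rank $2$ and linear systems on algebraic surfaces}, Ann. of Math. (2) \textbf{127} (1988), 309--316.

\bibitem[Roj21]{Roj} A.~Rojas, \emph{The basepoint-freeness threshold of a very general abelian surface}, arXiv:2107.01896.

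\bibitem[Sch22]{Sch} M.~Schmidt, \emph{Seshadri constants on abelian surfaces}, arXiv:2204.06444.

\bibitem[Yos01]{Yos} K.~Yoshioka, \emph{Moduli spaces of stable sheaves on abelian surfaces}, Math. Ann. \textbf{321} (2001), 817--884.

\bibitem[Zah23]{Zah} A.~Zahariuc, \emph{Interpolation of fat points on K3 and abelian surfaces}, arXiv:2312.12092.

\end{thebibliography}

\end{document}
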